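\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bn}{\bar\nabla}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title[An Alexandrov theorem at infinity]{An Alexandrov theorem at infinity for asymptotically Schwarzschild $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a Riemannian $3$-manifold whose metric agrees with a Schwarzschild metric of positive mass up to $o(|x|^{-1})$, and whose scalar curvature vanishes or satisfies a radial monotonicity condition. We show that every connected closed embedded constant mean curvature surface outside of a fixed compact set is a leaf of the canonical foliation. Nothing is assumed about its stability, genus, or area. As a consequence, the global uniqueness theorem of O.~Chodosh and M.~Eichmair for large stable CMC surfaces holds at the optimal rate of decay.
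\end{abstract}

\maketitle

\section{Introduction}

O.~Chodosh and M.~Eichmair \cite{CEfar,CEglobal} have shown that the large stable constant mean curvature surfaces in a scalar-flat, asymptotically Schwarzschild $3$-manifold are exactly the large leaves of its canonical foliation. In this paper, we weaken the asymptotic assumption in their theorem to the optimal rate. For surfaces that avoid a fixed compact set, we also remove the assumption of stability.

Let us fix the setting. We consider smooth, connected, complete Riemannian $3$-manifolds $(M,g)$ in which the complement of a compact set is identified with $\{x\in\R^3:|x|>1/2\}$. In this chart, we write
\[
g=\Big(1+\frac{m}{2|x|}\Big)^4\bar g+\sigma,
\]
where $\bar g$ is the Euclidean metric and $m>0$. Our assumption on the metric is that
\begin{equation}\label{A}
\partial_I\sigma=o(|x|^{-1-|I|})\qquad\text{for }|I|\le3.
\end{equation}
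Our assumption on the scalar curvature $R$ is that
\begin{equation}\label{B}
x^i\partial_i(|x|^2R)\le0\ \text{ outside of a compact set}\qquad\text{and}\qquad\partial_i\partial_jR=o(|x|^{-5}).
\end{equation}
It holds if $R=0$ outside of a compact set. Together, \eqref{A} and \eqref{B} imply that $R\ge0$ far out. Since the flux integrals that define the mass converge to $m$, it follows that $R$ is integrable.

We denote by $B_r$ the bounded region inside the coordinate sphere $S_r$, and by $r_0(\Sigma)$ the supremum of those $r$ for which a surface $\Sigma$ is disjoint from $B_r$. We say that $(M,g)$ has \emph{horizon boundary} if $\partial M$ is minimal (possibly empty) and contains every closed minimal surface in $M$.

The \emph{canonical foliation} of the end of $(M,g)$ by stable constant mean curvature spheres goes back to G.~Huisken and S.-T.~Yau \cite{HY}. Its existence in the present generality is due to C.~Nerz \cite{Nerz}; see also the proof by M.~Eichmair and T.~Koerber \cite{EKfol}. The uniqueness of the leaves among stable spheres that enclose a large compact set is proven in \cite{HY,QT,EKfol} in increasing generality. Stable surfaces that meet a given compact set are treated in \cite{CCE}. \emph{Outlying} stable spheres, which do not enclose the center, are treated in \cite{BE,CEfar,CEglobal} and \cite[Appendix E]{EKwill}, with a separate analysis for each of the cases where $r_0H$ is small, of order one, or large. These works combine to give the following result, which appears to be the strongest global uniqueness theorem available.

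\begin{theorem}[\cite{CEfar,CEglobal,EKwill}]\label{thm:known}
Let $(M,g)$ have horizon boundary and non-negative scalar curvature. Assume that $\partial_I\sigma=O(|x|^{-2-|I|})$ for $|I|\le5$ and that $x^i\partial_i(|x|^2R)\le0$. Then every connected closed embedded stable constant mean curvature surface of sufficiently large area is a leaf of the canonical foliation.
\end{theorem}

In exact Schwarzschild, S.~Brendle \cite{Brendle} has shown that stability is not needed. G.~Tian has asked whether, and under what conditions, it can be dispensed with in asymptotically Schwarzschild manifolds; see \cite[Section 1]{Ma}. S.~Ma \cite{Ma} has shown that some condition is necessary. He constructs such manifolds, with scalar curvature that is negative in places, which contain divergent unstable constant mean curvature spheres resembling chains of three round spheres. Our main result is that \eqref{B} is a sufficient condition.

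\begin{theorem}\label{thm:main}
Assume that $(M,g)$ satisfies \eqref{A} and \eqref{B}. There is $r_1>1$ such that every connected closed embedded constant mean curvature surface $\Sigma\subset M$ that is disjoint from $B_{r_1}$ is a leaf of the canonical foliation.
\end{theorem}

This is new even if $R=0$ and $\sigma$ decays as in Theorem \ref{thm:known}. In conjunction with \cite{CCE}, it gives the following extension of Theorem \ref{thm:known}.

\begin{theorem}\label{thm:stable}
Let $(M,g)$ have horizon boundary and non-negative scalar curvature, and assume \eqref{A} and \eqref{B}. Then every connected closed embedded stable constant mean curvature surface of sufficiently large area is a leaf of the canonical foliation.
\end{theorem}

Both theorems fail if $o$ is replaced by $O$ in \eqref{A}, even when $R=0$. Indeed, Y.~Mao and Z.~Tao \cite{MT} have sharpened the localization of A.~Carlotto and R.~Schoen \cite{CS}. Their construction, carried out with vanishing second fundamental form, gives scalar-flat metrics on $\R^3$ of positive mass that are Euclidean outside of a cone and satisfy $\partial_I(g-\bar g)=O(|x|^{-1-|I|})$ for $|I|\le3$. Every round sphere in the Euclidean region is a stable constant mean curvature surface.

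The exponent $2$ in \eqref{B} cannot be lowered either. In particular, it is not enough for $R$ to be non-negative and radially non-increasing.

\begin{theorem}\label{thm:example}
For every $\alpha<2$ there is a metric on the complement of a ball in $\R^3$ with $m=2$, $\partial_I\sigma=O(|x|^{-2-|I|})$ for all $I$, $R\ge0$, and $x^i\partial_i(|x|^\alpha R)\le0$, which admits a sequence of outlying stable constant mean curvature spheres whose area and inner radius $r_0$ tend to infinity.
\end{theorem}

We do not settle whether stability can also be dropped for surfaces that extend from $B_{r_1}$ far into the end. Nor do we claim that the numbers of derivatives in \eqref{A} and \eqref{B} are optimal.

A surface as in Theorem \ref{thm:main} could a priori consist of arbitrarily many bubbles, so we cannot start from a Lyapunov--Schmidt reduction. Instead, we solve a torsion problem in the enclosed region. This is R.~Reilly's approach to Alexandrov's theorem \cite{Reilly}, which J.~Li and C.~Xia \cite{LX} have adapted to sub-static manifolds. In exact Schwarzschild, our identity \eqref{identity} is their formula combined with Minkowski's. Such identities are used for stability estimates in fixed model spaces in \cite{MP,SX}.

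The difficulty here is that the terms due to $\sigma$ are, on the face of it, much larger than the effect of the mass that rules out outlying surfaces. We show that they are in fact small multiples of the natural energy. The reason is that the deficit in Reilly's formula defines a stress tensor whose divergence involves only the scalar curvature. Our treatment of this scalar curvature term develops the integration along rays in \cite[Section 2.2]{CEfar}.

\section{An integral identity}\label{sec:identity}

Suppose that Theorem \ref{thm:main} fails. Then there is a sequence of connected closed embedded constant mean curvature surfaces $\Sigma$, none of them a leaf, with $r_0(\Sigma)\to\infty$. We suppress the index. Through the end of Section \ref{sec:main}, the symbol $o(1)$ refers to this sequence, and the constants implicit in $O$ and $\lesssim$ are uniform along it. We discard finitely many terms whenever convenient.

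\subsection{Normalization}

In the chart, $\Sigma$ bounds a bounded open set $\Omega\subset\R^3$. Let $\nu$ be the outward unit normal and $H$ the mean curvature. Comparison with the smallest centered sphere enclosing $\Sigma$ shows that $H>0$. We rescale the chart and the metric so that
\[
H=2.
\]
Let $\mu$ be the rescaled mass, $\rho=\min_\Sigma|x|$, and $\delta=\mu/\rho=m/r_0(\Sigma)$. From now on, $B_t$ and $S_t$ are centered Euclidean balls and spheres in the rescaled chart. We put
\[
r=|x|,\qquad\theta=x/r,\qquad s=\max\{r,\rho\},\qquad\kappa=\mu/s,\qquad\omega=\kappa/(1+s^2).
\]
There is $\eps=o(1)$ such that $\kappa\le\delta\le\eps$ and, for $r\ge\rho/4$,
\[
|\partial^j\sigma|\le\eps\mu r^{-1-j}\quad(j\le3),\qquad|\partial^jR|\le\eps\mu r^{-3-j}\quad(j\le2).
\]
In this region we also have $R\ge0$ and $\Lambda:=-r\partial_rR-2R\ge0$.

After passing to a subsequence, either $\Omega\cap B_\rho=\emptyset$ throughout (the \emph{outlying} case) or $B_\rho\subset\Omega$ throughout (the \emph{on-center} case). In the second case, comparison with $S_\rho$ gives $\rho\le1+o(1)$. In both cases, $s\le5$ and hence $\kappa\lesssim\omega$ on $\Omega\cap B_5$.

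We use standard radial cut-off functions $\chi_0,\chi_1,\chi_2$ that increase from $0$ to $1$ on $[\rho/4,\rho/2]$, $[\rho/2,\rho]$, and $[4,5]$, respectively. A bar indicates a Euclidean operation and a dot the Euclidean inner product. For a vector $Z$, we write $Z_\theta=Z\cdot\theta$ and $Z^\perp=Z-Z_\theta\theta$. Integrals are with respect to $g$ unless $dx$ or $d\theta$ is displayed. We write $T=O_1(h)$ if $|T|+s|\partial T|\lesssim h$.

\subsection{Filling in the center}

Fix a smooth radial function $\varphi_0$ on $\R^3$ that equals $1/r$ for $r\ge1/4$, and let
\[
\phi=1+\frac{\mu}{2\rho}\varphi_0(x/\rho),\qquad f_0=2r\partial_r\phi,\qquad f=1+f_0/\phi .
\]
We replace $g$ by the metric $\phi^4\bar g+\chi_0\sigma$ on $\R^3$. This changes nothing where $r\ge\rho/2$. We have $|\partial^j(g-\bar g)|+|\partial^j(f-1)|\lesssim\kappa s^{-j}$ for $j\le3$. The position field $x$ satisfies $\frac12\mathcal L_x(\phi^4\bar g)=f\phi^4\bar g$. Therefore
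\begin{equation}\label{k}
k:=\tfrac12\mathcal L_xg-fg\qquad\text{satisfies}\qquad|\nabla^jk|\lesssim\eps\kappa s^{-j}\quad(j\le2).
\end{equation}
Let
\[
A=\chi_0\big(\Ric-\tfrac12Rg\big)+(1-\chi_0)\bn^2f_0 .
\]
Linearizing the curvature, we find
\begin{equation}\label{curv}
\Ric=-2\bn^2\phi-2(\bar\Delta\phi)\bar g+O_1(\eps\kappa s^{-2}),\qquad A=\bn^2f_0+O_1(\eps\kappa s^{-2}).
\end{equation}
Here we have used that both leading terms equal $\mu r^{-3}(\bar g-3\,\theta\otimes\theta)$ for $r\ge\rho/4$. The tensor
\[
\Theta=-2\bn^2\phi-2(\bar\Delta\phi)\bar g+(\bar\Delta f_0)\bar g-\bn^2f_0
\]
is rotationally symmetric, supported in $\bar B_{\rho/4}$, and of size $O(\mu\rho^{-3})$. We compute
\[
\Theta(\theta,\theta)=-4\phi''-4\phi'/r+2f_0'/r=0,\qquad\int\bar\tr\,\Theta\,dx=\int(-8\bar\Delta\phi+2\bar\Delta f_0)\,dx=24\pi\mu .
\]
Thus
\begin{equation}\label{Theta}
\Theta(x,\cdot)=0\qquad\text{and}\qquad\int\Theta\,dx=8\pi\mu\,\bar g .
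\end{equation}

\subsection{The torsion function}

Since $|\tr A|\lesssim\eps r^{-2}$, Hardy's inequality shows that the problem
\[
\Delta w-(\tr A)w=-3\ \text{ in }\Omega,\qquad w=0\ \text{ on }\Sigma
\]
is coercive. Its solution is smooth on $\bar\Omega$ and positive in $\Omega$, and $p:=-\partial_\nu w>0$ on $\Sigma$. We define
\[
V=\nabla^2w+g,\qquad U=V-wA,\qquad c=x+\bn w,\qquad W=\bn c=\bn^2w+\bar g .
\]
For a unit ball in Euclidean space, $U=V=W=0$, $p=1$, and $c$ is the center.

The tensor $U$ is trace-free, and
\[
\Div U=\big(\Ric+(\tr A)g-A\big)(\nabla w,\cdot)+w\,(d\tr A-\Div A).
\]
By the Bianchi identity, \eqref{curv}, and \eqref{Theta},
\begin{align}
\Div U&=-\tfrac12w\,dR&&\text{where }r\ge\rho/2,\label{divout}\\
\Div U&=\Theta(c,\cdot)+O\big(\eps\mu\rho^{-3}(|\nabla w|+w/\rho)\big)&&\text{in }B_\rho.\label{divin}
\end{align}
For a $2$-tensor $h$ on $\bar\Omega$, let
\[
\cT(h)=\int_\Omega\langle U,h\rangle+\int_\Sigma(1-p)\tr_\Sigma h .
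\]
This depends only on the symmetric part of $h$.

\begin{lemma}\label{lem:identity}
For every smooth vector field $Z$ on $\bar\Omega$,
\begin{equation}\label{stress}
\cT(\nabla Z)=-\int_\Omega(\Div U)(Z).
\end{equation}
Moreover, the vector field $Y=x+f\nabla w-w\nabla f$ satisfies
\begin{equation}\label{identity}
\cT(\nabla Y)=\int_\Omega f|U|^2+2\int_\Sigma f(1-p)^2+\cT(k)+\int_\Omega w\langle U,fA-\nabla^2f\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Along $\Sigma$, we have $\nabla^2w(\nu,\nu)=\Delta w+Hp=2p-3$. Hence $U(\nu,\cdot)=2(p-1)\nu-\nabla^\Sigma p$ and $\tr_\Sigma U=2(1-p)$. By the first variation formula,
\[
\int_\Sigma(1-p)\Div_\Sigma Z=\int_\Sigma g\big(Z,\nabla^\Sigma p+2(1-p)\nu\big)=-\int_\Sigma U(\nu,Z).
\]
Now \eqref{stress} follows from the divergence theorem. The symmetric part of $\nabla Y$ is $k+fU+w(fA-\nabla^2f)$, which gives \eqref{identity}.
\end{proof}

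\section{Estimates in terms of the energy}

We introduce
\[
b=\kappa s^{-2}w,\qquad D=\int_\Omega|U|^2+\int_\Sigma(1-p)^2,\qquad E=D+\int_\Omega b^2>0 .
\]
We will show that the error terms in \eqref{identity} are $O(\eps E)$ and that, in the outlying case, $E\lesssim D$.

\subsection{Estimating the gradient}

Let
\[
u=|U|+b,\qquad n=(|\nabla w|^2+2w)^{1/2},\qquad\psi=\min\{|n-1|,1\}.
\]
The function $n^2$ is H.~Weinberger's $P$-function \cite{Weinberger}. Note that $n=p$ on $\Sigma$ and that $\nabla n=V(\nabla w,\cdot)/n$. Thus $|\nabla n|\le|V|\lesssim u$. Also, $\int_\Omega u^2\lesssim E$.

\begin{lemma}\label{lem:basic}
Each of the following quantities is $O(E)$:
\begin{enumerate}[\upshape(i)]
\item $\int_{\Omega\setminus B_4}\big((n-1)^2+(w-2)_+^2\big)$;
\item $\int_\Omega\psi^2$;
\item $\int_\Omega\omega^2\big(1+(1+s^{-2})n^2\big)+\int_\Sigma\omega^2$.
\end{enumerate}
\end{lemma}

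\begin{proof}
(i) Let $x\in\Omega\setminus B_4$. The Euclidean distance from $x$ to $\Sigma$ is at most $3/2$. Otherwise, we could move the ball of radius $3/2$ about $x$ radially outwards until it touches $\Sigma$ from the inside. This is impossible, since its boundary has mean curvature $4/3+O(\eps)<2$.

A shortest geodesic $\gamma$ from $\Sigma$ to $x$ therefore has length less than $2$ and stays in $\{r\ge1\}$, where $|\Ric|\lesssim\eps$. By the Riccati equation, the parallel surfaces have positive mean curvature along $\gamma$. As in \cite{HK}, the Jacobian $J(t)$ of the normal exponential map is then non-increasing along $\gamma$. The quantity
\[
q(t)=|p(\gamma(0))-1|+\int_0^t|V|(\gamma(t'))\,dt'
\]
satisfies $|n(\gamma(t))-1|\le q(t)$, $w(\gamma(t))\le2+2q(t)$, and
\[
q(t)^2J(t)\lesssim(p(\gamma(0))-1)^2+\int_0^t|V|^2J\,dt'.
\]
We integrate over the parameters $(\gamma(0),t)$ of the points of $\Omega\setminus B_4$. Since the normal exponential map is injective before the cut locus, we obtain (i).

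(ii) We multiply the equation for $w$ by $\psi^2$ and integrate by parts. As $\nabla\psi=0$ where $n>2$, this gives
\[
3\int_\Omega\psi^2=\int_\Omega\big(\psi^2w\tr A+2\psi\,g(\nabla\psi,\nabla w)\big)+\int_\Sigma\psi^2p\lesssim\int_\Omega\psi u+\int_\Sigma(1-p)^2 .
\]

(iii) The weight $\zeta=\omega^2(1+s^{-2})$ satisfies $|\nabla\zeta|\lesssim\zeta/s$. Multiplying the equation by $\zeta w$, we find
\[
\int_\Omega\zeta n^2\lesssim\int_\Omega\zeta(w+s^{-2}w^2)\le\int_\Omega(b\,\omega+b^2).
\]
Since $\omega^2\lesssim\zeta n^2+\psi^2$, the bound for the integral over $\Omega$ follows from this, (ii), and Young's inequality. Finally, $\omega^2\lesssim\omega^2p+(1-p)^2$ on $\Sigma$, and
\[
\int_\Sigma\omega^2p=-\int_\Omega\Div(\omega^2\nabla w)\lesssim\int_\Omega\omega^2(1+b+n/s)\lesssim E.\qedhere
\]
\end{proof}

We record some consequences. For a constant $t>0$,
\begin{equation}\label{easy}
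|h|\le t(\omega+\psi)\qquad\text{implies}\qquad|\cT(h)|\lesssim tE .
\end{equation}
Comparing the connections of $g$ and $\bar g$, we see that
\begin{equation}\label{W}
|W|\lesssim u+\kappa+\kappa|\nabla w|/s\lesssim\kappa+v,\qquad\text{where}\qquad v=u+\kappa(|\nabla w|/s-1)_+ .
\end{equation}
Using (iii) in $B_4$ and (i) outside of $B_4$, we obtain
\begin{equation}\label{v}
\int_\Omega v^2+\int_{\Omega\cap B_5}\big(\kappa^2+|W|^2\big)\lesssim E .
\end{equation}

\subsection{Estimating \texorpdfstring{$\cT(k)$}{T(k)}}

We have no control of $V$ along $\Sigma$. The following lemma makes up for this.

\begin{lemma}\label{lem:null}
Let $t>0$ and let $P$ be a smooth $2$-tensor on $\bar\Omega$ supported in $\{1/2\le n\le2\}\cap\{s\ge1/2\}$, with $|P|\le t$ and $|\nabla P|\le t(1+|V|)$. Then the tensor $(PV)_{il}=P_i{}^jV_{jl}$ satisfies $|\cT(PV)|\lesssim tE$.
\end{lemma}

\begin{proof}
The integral over $\Omega$ is clearly $O(tE)$. Let $y=-\nabla w$, so that $\nabla y=g-V$, and let
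\[
F^{ilj}=\frac{1-n}{n}\big(y^iP^{lj}-y^lP^{ij}\big).
\]
Since $y=p\nu$ on $\Sigma$, we have $\nu_iF^{ilj}V_{lj}=(1-p)\tr_\Sigma(PV)$. The integral over $\Sigma$ is therefore equal to
\[
\int_\Omega\Big((\nabla_iF^{ilj})V_{lj}+\tfrac12F^{ilj}(\nabla_iV_{lj}-\nabla_lV_{ij})\Big).
\]
We have $|F|\lesssim t\psi$ and $|\nabla F|\lesssim t(\psi+|V|)$. By the Ricci identity, $|\nabla_iV_{lj}-\nabla_lV_{ij}|\lesssim\kappa s^{-2}\lesssim\omega$ on the support of $F$. The assertion follows from Lemma \ref{lem:basic}.
\end{proof}

Fix a smooth function $\beta:\R\to[0,1]$ that is supported in $[1/2,2]$ and equal to $1$ on $[3/4,3/2]$. We abbreviate $\beta=\beta(n)$ and note that $1-\beta\lesssim\psi$.

\begin{lemma}\label{lem:k}
We have $|\cT(k)|\lesssim\eps E$. Consequently,
\begin{equation}\label{upper}
\tfrac12D\le\cT(\nabla Y)+O(\eps E).
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde k=\chi_2k$. On $\bar\Omega$, this tensor also satisfies the estimates \eqref{k}. By \eqref{easy}, $\cT(k)=\cT(\beta\tilde k)+O(\eps E)$. With $y=-\nabla w$, let
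\[
Z_i=\beta\,\big(\tilde k_{ij}y^j-\tfrac12(\nabla_i\tilde k_{jl})y^jy^l\big).
\]
Using $\nabla y=g-V$ and $\nabla n=-V(y,\cdot)/n$, we compute
\[
\nabla_lZ_i=\beta\tilde k_{il}+\beta(\nabla_l\tilde k_{ij}-\nabla_i\tilde k_{lj})y^j-\tfrac12\beta(\nabla_l\nabla_i\tilde k)(y,y)+(PV)_{il},
\]
where $P$ is as in Lemma \ref{lem:null} with $t\lesssim\eps$. The second term on the right is antisymmetric and the third is $O(\eps\omega)$. By \eqref{easy}, Lemma \ref{lem:null}, \eqref{stress}, and \eqref{divout},
\[
\cT(\beta\tilde k)=\frac12\int_\Omega w\,Z(R)+O(\eps E).
\]
On the support of $Z$, we have $w\le2$ and $|\nabla\tilde k||\nabla R|+|\tilde k||\nabla^2R|\lesssim\eps\omega^2$. Thus
\[
\int_\Omega w\,Z(R)=\frac12\int_\Omega w^2\Div\big(\beta\,\tilde k(\nabla R,\cdot)\big)+O(\eps E)=O\Big(\eps\int_\Omega(\omega^2+\omega|V|)\Big)+O(\eps E)=O(\eps E).
\]
Finally, $w|fA-\nabla^2f|\lesssim\eps b$ by \eqref{curv}, so \eqref{upper} follows from \eqref{identity}.
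\end{proof}

\subsection{Estimating the scalar curvature term}

Let $\Omega'=\Omega\cap\{\rho/2<r<4\}$. The vector field $e$ in the next lemma will be zero except in Section \ref{sec:refined}.

\begin{lemma}\label{lem:R}
Let $e$ be a smooth vector field on $\bar\Omega$ supported in $\{r<4,\ s\ge1/2\}$ with $|e|\le1$ and $|\bn e|\lesssim\kappa+v$. Let $\tilde c=c-e$. Then
\[
\int_\Omega\chi_1w\,(Y-e)(R)\lesssim\eps E+\eps\int_{\Omega'}\Big(\frac{b\,(\tilde c_\theta)_-}{r}+|e|^2|\tilde c|^2\Big).
\]
\end{lemma}

\begin{proof}
Write the volume element of $g$ as $J\,dx$. Then
\begin{align*}
Jw\,(Y-e)(R)&=w\,\tilde c\cdot\bn R+(J-1)w\,(x-e)\cdot\bn R\\
&\qquad+\tfrac12(Jfg^{ij}-\delta^{ij})\,\partial_i(w^2)\,\partial_jR-Jw^2g(\nabla f,\nabla R).
\end{align*}
The second line contributes $O(\eps\int_\Omega b^2)$, after an integration by parts in its first term. The term $(J-1)w\,e\cdot\bn R$ contributes $O(\eps E)$ by \eqref{v}. Also, $|(J-1)w\,x\cdot\bn R|\lesssim\kappa w(\Lambda+R)$.

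For every vector field $Z$, we have
\begin{equation}\label{divperp}
\overline{\Div}\,Z^\perp=\tr^\perp\bn Z-2Z_\theta/r,
\end{equation}
where $\tr^\perp$ is the Euclidean trace over $\theta^\perp$. Since $(\bn w)^\perp=c^\perp$, it follows that, for every radial weight $\chi$ supported in $\{r\ge\rho/2\}$,
\begin{equation}\label{tangential}
\int_\Omega\chi w\,Z^\perp\cdot\bn R\,dx=\int_\Omega\chi R\,\big(2wZ_\theta/r-c^\perp\cdot Z^\perp-w\tr^\perp\bn Z\big)\,dx .
\end{equation}
We apply this with $Z=\tilde c$ and $\chi=\chi_1$, and use $\partial_rR=-(\Lambda+2R)/r$ for the radial part. The terms $2wR\,\tilde c_\theta/r$ cancel. Since $w\Lambda+wR\lesssim\eps b$, we obtain from \eqref{W} and \eqref{v} that
\begin{equation}\label{Rterm}
\int_\Omega\chi_1w\,(Y-e)(R)\le\int_\Omega\chi_1\Big(w\Lambda\Big(C\kappa-\frac{\tilde c_\theta}{r}\Big)-R|\tilde c^\perp|^2+R|e||\tilde c|+C\kappa wR\Big)dx+C\eps E .
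\end{equation}

Outside of $B_4$, we have $\tilde c=c$ and
\begin{equation}\label{cfar}
2c_\theta/r\ge1-|n-1| .
\end{equation}
There, the first term in \eqref{Rterm} is at most $C\eps b|n-1|$. In $\Omega'$, it is at most $C\eps b\,(\kappa+(\tilde c_\theta)_-/r)$. The third term is at most $C\eps(\omega^2+|e|^2|\tilde c|^2)$. The part of the fourth term in $B_5$ is $O(\eps b\kappa)$. In view of Lemma \ref{lem:basic} and \eqref{v}, it remains to absorb the rest of the fourth term into the second.

To this end, we apply \eqref{tangential} with $Z=c$ and $\chi=\chi_2\kappa$. Its left-hand side equals
\[
-\frac12\int_\Omega\chi_2\kappa\,w^2\,\overline{\Div}(\bn R)^\perp dx=O(\eps E).
\]
Using \eqref{cfar}, \eqref{W}, and $\kappa\le\eps$, we conclude that
\[
(1-C\eps)\int_\Omega\chi_2\kappa wR\,dx\le\eps\int_\Omega\chi_2R|c^\perp|^2dx+C\eps E .
\]
Since $\chi_2\le\chi_1$ on $\Omega$, this completes the proof.
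\end{proof}

We control the negative part of $c_\theta$ by means of the function $z=w-r\partial_rw-r^2/2$. It satisfies
\begin{equation}\label{z}
\frac{c_\theta}{r}=\frac12+\frac{w-z}{r^2}\qquad\text{and}\qquad\partial_rz=-r\,W(\theta,\theta).
\end{equation}
In particular, $(c_\theta)_-\le z_+/r$. Let $\Omega_0$ be the set of $x$ such that the segment from $0$ to $x$ lies in $\Omega$. It is empty in the outlying case. For $x\in\Omega'$, let $z_0(x)=|z(\rho\theta/2)|$ if $x\in\Omega_0$ and $z_0(x)=0$ otherwise. Outside of $B_4$, let $z_0=0$.

\begin{lemma}\label{lem:z}
We have $\int_{\Omega\setminus B_{\rho/2}}r^{-4}(z-z_0)_+^2\lesssim E$.
\end{lemma}

\begin{proof}
Where a ray from the origin enters $\Omega$, we have $w=0$ and $\partial_rw\ge0$, so $z\le0$. By \eqref{z}, it follows that, on $\Omega'$,
\[
(z-z_0)(r\theta)\le\int_{\rho/2}^r t\,(1_\Omega|W|)(t\theta)\,dt .
\]
Hardy's inequality on each ray gives $\int_{\Omega'}r^{-4}(z-z_0)_+^2\lesssim\int_{\Omega'}|W|^2\lesssim E$. For $r\ge4$, we have $|\bn w|\le5n/4$ and $2+5r/4-r^2/2<0$. Hence $z_+\lesssim(w-2)_++r|n-1|$ there, and Lemma \ref{lem:basic} applies.
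\end{proof}

\subsection{Estimating \texorpdfstring{$E$}{E}}

The curvature of Schwarzschild prevents $U$ from being small. We make this quantitative without using pointwise bounds for $w$. Let
\[
N=|\bn w|^2+w+w^2/r^2\qquad\text{and}\qquad\varpi=\chi_1^2\mu^2r^{-6}.
\]
Note that $N>0$ on $\bar\Omega\setminus\{0\}$ and that $\varpi w^2$ is comparable to $\chi_1^2b^2$.

\begin{lemma}\label{lem:lower}
We have
\begin{equation}\label{moment}
\Big|\int_\Omega\varpi\,\frac{w^3}{N}\,\frac{c_\theta}{r}\,dx\Big|\lesssim(D/E+\eps)^{1/4}E
\end{equation}
and
\begin{equation}\label{lower}
E\lesssim D+\int_{\Omega\cap B_\rho}b^2+\delta^2\int_{\Omega'}r^{-4}z_0^2 .
\end{equation}
\end{lemma}

\begin{proof}
We work in $\{r\ge\rho/2\}$. Let
\[
\tau^2=\frac{w+w^2/r^2}{N}=1-\frac{|\bn w|^2}{N}\qquad\text{and}\qquad\Gamma=\frac{w|W|}{N}.
\]
We have $|\bn N|\lesssim N^{1/2}(1+|W|+N^{1/2}/r)$. By \eqref{W}, $\Gamma\lesssim uw/N+\kappa$. Since $bw/N\lesssim\kappa$, we obtain
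\begin{equation}\label{N}
wN^{-3/2}|\bn N|\lesssim\tau+\Gamma\qquad\text{and}\qquad b\,\Gamma\lesssim\eps u .
\end{equation}
We will estimate
\[
I_\perp=\int_\Omega\varpi w^2\frac{|c^\perp|^2}{N}\,dx\qquad\text{and}\qquad I_0=\int_\Omega\varpi w^2\tau^2\,dx .
\]

Let $\xi$ be a vector with $\xi\cdot\theta=0$. We claim that
\begin{equation}\label{codazzi}
\theta^i\xi^j\theta^l(\nabla_iU_{jl}-\nabla_jU_{il})=-3\mu r^{-3}\,\xi\cdot c^\perp+O\big(\eps\mu r^{-3}N^{1/2}|\xi|\big).
\end{equation}
Indeed, by \eqref{curv}, the curvature tensor is to leading order that of Schwarzschild, where radial planes have sectional curvature $-\mu r^{-3}$. Commuting the derivatives of $\nabla^2w$ thus contributes $-\mu r^{-3}\xi\cdot c^\perp$. The terms $-\partial_iw\,A_{jl}+\partial_jw\,A_{il}$ contribute $-2\mu r^{-3}\xi\cdot c^\perp$. The terms $w(\nabla_iA_{jl}-\nabla_jA_{il})$ are part of the error, because the leading term of $A$ is a Euclidean Hessian.

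We take $\xi=\chi_1^2\mu r^{-3}w^2N^{-1}c^\perp$, which vanishes on $\Sigma$. By \eqref{N}, $|\xi|/r+|\bn\xi|\lesssim b(1+\Gamma)\lesssim u$. Integrating \eqref{codazzi} by parts, we find
\[
I_\perp\lesssim\int_\Omega(|U|u+\eps b^2)\lesssim(D/E+\eps)^{1/2}E .
\]

Next, we integrate the Euclidean divergence of $\varpi w^3N^{-1}c^\perp$ over $\Omega$. By \eqref{divperp} and \eqref{N},
\[
\Big|\int_\Omega\varpi\,\frac{w^3}{N}\,\frac{c_\theta}{r}\,dx\Big|\lesssim\int_\Omega\varpi w^2\Big(\frac{|c^\perp|}{N^{1/2}}+\Gamma\Big)dx\lesssim I_\perp^{1/2}E^{1/2}+\eps E .
\]
This proves \eqref{moment}. Let $\mathcal Z=\int_{\Omega\setminus B_{\rho/2}}r^{-4}z_+^2$. By \eqref{z} and because $w^2\le r^2N$,
\[
I_0\le2\int_\Omega\varpi\,\frac{w^3}{N}\Big(\frac{c_\theta}{r}+\frac{z}{r^2}\Big)dx\lesssim(D/E+\eps)^{1/4}E+\delta\,\mathcal Z^{1/2}E^{1/2}.
\]

Finally, we integrate the Euclidean divergence of $\varpi w^3N^{-1}\bn w$. The term where the derivative falls on $w^3$ is $3\varpi w^2(1-\tau^2)$. By \eqref{N}, all other terms are $O(\chi_1b^2(\tau+\Gamma))$. Thus
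\[
\int_\Omega\varpi w^2dx\lesssim I_0^{1/2}E^{1/2}+\eps E .
\]
Combining these estimates, we arrive at
\[
1\lesssim\frac DE+\frac1E\int_{\Omega\cap B_\rho}b^2+\Big(\frac DE+\eps\Big)^{1/8}+\Big(\frac{\delta^2\mathcal Z}{E}\Big)^{1/4}.
\]
It follows that $E\lesssim D+\int_{\Omega\cap B_\rho}b^2+\delta^2\mathcal Z$. By Lemma \ref{lem:z}, $\mathcal Z\lesssim E+\int_{\Omega'}r^{-4}z_0^2$. Since $\delta\to0$, this gives \eqref{lower}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

By \eqref{stress} and \eqref{divout}, every vector field $Z$ satisfies
\begin{equation}\label{split}
\cT(\nabla Z)=\frac12\int_\Omega\chi_1w\,Z(R)-\int_{\Omega\cap B_\rho}(1-\chi_1)(\Div U)(Z).
\end{equation}
From \eqref{upper}, Lemma \ref{lem:R} with $e=0$, and Lemma \ref{lem:z}, we obtain
\begin{equation}\label{first}
\frac12D+\int_{\Omega\cap B_\rho}(1-\chi_1)(\Div U)(Y)\lesssim\eps E+\eps\int_{\Omega'}r^{-2}b\,z_0 .
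\end{equation}

\subsection{The outlying case}

Here $\Omega\cap B_\rho=\emptyset$ and $z_0=0$. By \eqref{lower} and \eqref{first}, $E\lesssim D\lesssim\eps E$. This is impossible, since $E>0$.

We are therefore in the on-center case. We first show that $\Omega$ contains an almost centered unit ball. We then improve the estimate for $D$ and use it to rule out further bubbles.

\subsection{Estimating the center}

Let $a$ be the Euclidean mean of $c$ over $B_\rho$, and let
\[
\ell=|a|+\rho+(E/\rho)^{1/2}.
\]
For $\theta\in\mathbb S^2$, define
\[
\Xi(\theta)=|c(\rho\theta/2)-a|+\int_{\rho/2}^4(1_\Omega|W|)(t\theta)\,dt .
\]
By \eqref{v} and the Poincar\'e, trace, and Cauchy--Schwarz inequalities,
\begin{equation}\label{poincare}
\int_{B_\rho}|c-a|^2\lesssim\rho^2E\qquad\text{and}\qquad\int_{\mathbb S^2}\Xi^2d\theta\lesssim E/\rho .
\end{equation}
We integrate $\partial_rc=W(\theta,\cdot)$ along rays. Since $c_\theta\ge\rho$ where a ray enters $\Omega$, we find
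\begin{equation}\label{rays}
|c-a|\le\Xi\ \text{ on }\Omega'\cap\Omega_0\qquad\text{and}\qquad c_\theta\ge\rho-\Xi\ \text{ on }\Omega'\setminus\Omega_0 .
\end{equation}
The function $w+|x-a|^2/2$ has gradient $c-a$ and Hessian $W$. By the Sobolev embedding $W^{2,2}\subset C^0$, its oscillation on $\bar B_\rho$ is $O((\rho E)^{1/2})$. As $w$ vanishes at some $x_0\in S_\rho$,
\begin{equation}\label{wball}
w=\tfrac12\big(|x_0-a|^2-|x-a|^2\big)+O\big((\rho E)^{1/2}\big)\qquad\text{on }\bar B_\rho .
\end{equation}
These estimates give
\[
\sup_{B_\rho}w\lesssim\rho\ell,\qquad\int_{B_\rho}\big(|\nabla w|^2+|c|^2\big)\lesssim\rho^3\ell^2,\qquad\int_{\mathbb S^2}z(\rho\theta/2)^2d\theta\lesssim\rho^2\ell^2 .
\]
They also give $w\lesssim r(\ell+\Xi)$ on $\Omega'\cap\Omega_0$, because $\partial_rw\le|c|$. It follows that
\[
\int_{B_\rho}b^2+\delta^2\int_{\Omega'}r^{-4}z_0^2\lesssim\delta\mu\ell^2\qquad\text{and}\qquad\int_{\Omega'}r^{-2}b\,z_0\lesssim\mu\ell^2 .
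\]
In particular, by \eqref{lower},
\begin{equation}\label{Ecenter}
E\lesssim D+\delta\mu\ell^2 .
\end{equation}
In $B_\rho$, we have $Y=c+O(\delta(|\nabla w|+w/\rho))$. By \eqref{divin}, \eqref{Theta}, and \eqref{poincare},
\[
\int_{B_\rho}(1-\chi_1)(\Div U)(Y)=\int\Theta(c,c)\,dx+O(\eps\mu\ell^2)\ge4\pi\mu|a|^2-C\delta E-C\eps\mu\ell^2 .
\]
Now \eqref{first} and \eqref{Ecenter} show that $E+\mu|a|^2\lesssim\eps(E+\mu\ell^2)$. Since $\mu\ell^2\lesssim\mu|a|^2+\mu\rho^2+\delta E$, we conclude that
\begin{equation}\label{rough}
E+\mu|a|^2\lesssim\eps\mu\rho^2 .
\end{equation}

Thus $a=o(\rho)$ and $E\lesssim\eps^2\rho^3$. By \eqref{wball}, $w=(\rho^2-r^2)/2+o(\rho^2)$ on $\bar B_\rho$. By \eqref{poincare}, $\Xi(\theta)\le\eps^{1/2}\rho$ for all $\theta$ outside of a set of measure $O(\eps)$. For these $\theta$, \eqref{rays} gives $\bn w=-x+o(\rho)$ along the ray from $\rho\theta$ until it leaves $\Omega'$. As $w>0$ in $\Omega$, the ray first meets $\Sigma$ at radius $(1+o(1))\rho$, at a point where $p=(1+o(1))\rho$. These points cover a part of $\Sigma$ of area at least $\rho^2$. Hence
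\[
(1-\rho+o(1))^2\rho^2\lesssim D=o(\rho^2).
\]
We have shown that
\begin{equation}\label{limits}
\rho\to1,\qquad\mu\to0,\qquad a\to0,\qquad E\to0,\qquad\vol(\Omega'\cap\Omega_0\setminus B_\rho)\to0 .
\end{equation}
Moreover, by Lemma \ref{lem:basic} (iii) and \eqref{Ecenter},
\begin{equation}\label{Emu}
\mu^2\lesssim\int_{B_\rho}\omega^2\lesssim E\lesssim D+\mu^2 .
\end{equation}

\subsection{Improving the estimate for \texorpdfstring{$D$}{D}}\label{sec:refined}

A second bubble would contribute about $\mu^2$ to $D$, which is too little to be detected by \eqref{rough}. To do better, we subtract from $Y$ its approximate value $a$ on the central bubble.

Fix a smooth function $\eta:\R^3\to[0,1]$ that equals $1$ on $B_{1/4}$ and vanishes outside of $B_{1/2}$. Let
\[
e=\eta(c)\,\beta(n)\,a\qquad\text{and}\qquad\tilde c=c-e .
\]
On the support of $e$, we have $r\le|c|+|\bn w|<4$ and $W=V+O(\mu)$. Thus $e$ is as in Lemma \ref{lem:R}. Moreover, $\nabla e=PV+O(|a|\omega)$, where $P$ is as in Lemma \ref{lem:null} with $t\lesssim|a|$. By that lemma and \eqref{easy},
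\begin{equation}\label{Te}
\cT(\nabla e)=o(E).
\end{equation}

Since $|a|\le1/8$, we have $|\tilde c|\lesssim|c-a|+\psi$ everywhere. By \eqref{poincare}, \eqref{rays}, and Lemma \ref{lem:basic} (ii),
\[
\int_{\Omega_0\cap B_4}|\tilde c|^2\lesssim E .
\]
On $\Omega'\setminus\Omega_0$, we claim that $(\tilde c_\theta)_-+|e||\tilde c|\lesssim\Xi$. Where $\Xi\le1/4$, we have $c_\theta\ge1/2$ by \eqref{rays}, so $e=0$ and the left-hand side vanishes. Elsewhere, it is $O(1+\Xi)=O(\Xi)$. Lemma \ref{lem:R} therefore gives
\[
\int_\Omega\chi_1w\,(Y-e)(R)\lesssim\eps E .
\]
By \eqref{divin}, \eqref{poincare}, and \eqref{limits}, $\|\Div U\|_{L^2(B_\rho)}=o(\mu)$. By \eqref{Emu}, $\|Y-e\|_{L^2(B_\rho)}\lesssim E^{1/2}+\mu\lesssim E^{1/2}$. We insert these estimates into \eqref{split} with $Z=Y-e$ and find that $\cT(\nabla(Y-e))\le o(E)$. In conjunction with \eqref{Te}, \eqref{upper}, and \eqref{Emu}, this shows that
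\begin{equation}\label{refined}
D=o(E)\qquad\text{and}\qquad E\lesssim\mu^2 .
\end{equation}

\subsection{Concluding the proof}

By \eqref{moment} and \eqref{refined},
\[
\int_\Omega\chi_1^2r^{-7}\frac{w^3}{N}\,c_\theta\,dx\to0 .
\]
We have $(c_\theta)_-\le|a|+\Xi$ on $\Omega'$ by \eqref{rays}, and $(c_\theta)_-\le2|n-1|$ outside of $B_4$. Hence $(c_\theta)_-\to0$ in $L^2(\Omega\setminus B_{\rho/2})$. Using $w^3/N\le r^2w$ and $\int_\Omega b^2\lesssim\mu^2$, we see that the negative part of the integrand has integral $o(1)$. Therefore, so does its positive part.

Outside of a set of volume $o(1)$, every point of $\Omega'\setminus B_\rho$ satisfies $n\le2$ and $c_\theta\ge1/2$. This follows from Lemma \ref{lem:basic} (ii), \eqref{poincare}, \eqref{rays}, and \eqref{limits}. At such points, $N\lesssim1$. Consequently, $w\to0$ in measure on $\Omega'\setminus B_\rho$.

We extend $w$ by zero. By Lemma \ref{lem:basic} (iii) and \eqref{refined}, $w$ is bounded in $W^{1,2}(B_4)$ and $\Sigma\cap B_4$ has bounded area. In view of \eqref{wball}, $w\to(1-r^2)_+/2$ weakly in $W^{1,2}(B_4)$ and strongly in $L^2(B_4)$. For $\zeta\in C_c^\infty(B_4\setminus\bar B_1)$, multiplying the equation for $w$ by $\zeta^2w$ now shows that $\int_\Omega\zeta^2n^2\to0$. Since $1\lesssim n^2+\psi^2$, we obtain $\int_\Omega\zeta^2\to0$. Thus $1_\Omega\to1_{B_1}$ in $L^1(B_4)$. For every $\zeta\in C_c^\infty(B_4)$, it follows that
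\[
\int_\Sigma\zeta p=\int_\Omega\big((3-w\tr A)\zeta-g(\nabla\zeta,\nabla w)\big)\to\int_{B_1}(3\zeta+x\cdot\bn\zeta)\,dx=\int_{S_1}\zeta\,d\theta .
\]
As $\int_\Sigma(1-p)^2\to0$, the area measure of $\Sigma$ converges in $B_4$ to that of $S_1$, with multiplicity one.

Recall that $H=2$ and that $g\to\bar g$ in $C^3(B_4)$. By the monotonicity formula, $\Sigma\cap B_3$ converges to $S_1$ in Hausdorff distance. Since $\Sigma$ is connected, it lies in $B_2$. By Allard's theorem \cite{Allard} and Schauder estimates, $\Sigma$ converges to $S_1$ as a graph in $C^2$. Since $\mu\to0$, the surfaces are large before rescaling.

We now use the local uniqueness of the canonical foliation proven in \cite[Section 2]{EKfol}. Suppose that $g$ is $C^3$-asymptotically flat with positive mass and integrable scalar curvature $R=o(|x|^{-3})$. If $\Sigma_j$ are constant mean curvature spheres such that $\lambda_j^{-1}\Sigma_j\to S_1$ in $C^2$ for some $\lambda_j\to\infty$, then $\Sigma_j$ is a leaf for all large $j$. (Such spheres belong to the Lyapunov--Schmidt family constructed there, whose reduced area functional is strictly convex.) This contradicts the choice of our sequence and completes the proof of Theorem \ref{thm:main}. \qed

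\section{Proof of Theorem \ref{thm:stable}}

We use the following result of A.~Carlotto, O.~Chodosh, and M.~Eichmair \cite[Theorem 1.10]{CCE}. Let $(M,g)$ be asymptotically flat with horizon boundary and $R\ge0$. Assume that it contains no properly embedded totally geodesic flat plane along which $R$ vanishes. Then every connected closed stable constant mean curvature surface of sufficiently large area is disjoint from any given compact set.

Along such a plane, the Gauss and Codazzi equations would give $\Ric(\nu,\cdot)=0$. By \eqref{A}, however,
\[
\Ric=m|x|^{-3}(\bar g-3\,\theta\otimes\theta)+o(|x|^{-3})
\]
is non-degenerate far out. Thus there is no such plane. Large stable constant mean curvature surfaces are therefore disjoint from $B_{r_1}$, and Theorem \ref{thm:main} applies. \qed

\section{Proof of Theorem \ref{thm:example}}

As in \cite{BE,CEfar}, we prescribe the scalar curvature on a sparse sequence of scales. Here we concentrate it near a line.

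Fix $\gamma$ with $\max\{\alpha,0\}<\gamma<2$. Let $\zeta$ be a smooth non-increasing function that equals $1$ on $(-\infty,10]$ and $0$ on $[11,\infty)$. Let $h\ge0$ be a smooth even function on $\mathbb S^2$, to be chosen below. With $\lambda_j=2^{j^2}$, define
\[
Q_0(y)=|y|^{-\gamma}\zeta(|y|)\,h(y/|y|)\qquad\text{and}\qquad Q(x)=\sum_{j\ge1}\lambda_j^{-4}Q_0(x/\lambda_j)\quad\text{for }|x|\ge1.
\]
We extend $Q$ to a smooth even function on $\R^3$. Then $\partial_IQ=O(r^{-4-|I|})$ and $\partial_r(r^\gamma Q)\le0$ for $r\ge1$. Moreover, $\lambda_j^4Q(\lambda_j\,\cdot)\to Q_0$ locally uniformly away from the origin. The function
\[
\varphi(x)=\frac1{32\pi}\int_{\R^3}\Big(\frac1{2|x-y|}+\frac1{2|x+y|}-\frac1{|x|}\Big)Q(y)\,dy
\]
solves $-8\bar\Delta\varphi=Q$ away from the origin. The kernel is $O(|y|^2r^{-3})$ for $|y|\le r/2$, so $\varphi=O(r^{-2})$. By elliptic estimates, $\partial_I\varphi=O(r^{-2-|I|})$. Outside of a large ball, let
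\[
g=(1+r^{-1}+\varphi)^4\,\bar g .
\]
Then $R=(1+r^{-1}+\varphi)^{-5}Q\ge0$ and, far out,
\[
r\partial_r(r^\alpha R)\le\big(\alpha-\gamma+O(r^{-1})\big)r^\alpha R\le0 .
\]

We recall the Lyapunov--Schmidt reduction of \cite{BE} in the form stated in \cite[Section 2]{CEfar}. For $\xi$ in a compact subset of $\{|\xi|>1\}$ and $\lambda$ large, there are spheres $\Sigma_{(\xi,\lambda)}$ close to the boundary of the ball $B=B_\lambda(\lambda\xi)$ whose area is
\[
4\pi\lambda^2+\frac\pi2F_0(|\xi|)+\frac12\int_{\partial B}\tr_{\partial B}\sigma-\frac1\lambda\int_B\tr\sigma+o(1)\qquad\text{as }\lambda\to\infty .
\]
The integrals are Euclidean, and $F_0$ is a continuous function that does not depend on $\sigma$. Local minima of the area as a function of $\xi$ correspond to stable constant mean curvature spheres. In our case, $\sigma=(4\varphi+O(r^{-3}))\bar g$. By Green's formula, the area of $\Sigma_{(\xi,\lambda_j)}$ equals
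\[
4\pi\lambda_j^2+\frac\pi2F_0(|\xi|)-\frac14\Phi(\xi)+o(1),\qquad\text{where}\qquad\Phi(\xi)=\int_{\R^3}(1-|y-\xi|^2)_+\,Q_0(y)\,dy .
\]

Consider the cylinder $C=\{\xi:2\le\xi_3\le12,\ \xi_1^2+\xi_2^2\le1\}$. As $h$ tends to the sum of the Dirac masses at $\pm e_3$, $\Phi$ converges uniformly on $C$ to
\[
\Phi_0(\xi)=\int_0^\infty(1-|te_3-\xi|^2)_+\,t^{2-\gamma}\zeta(t)\,dt .
\]
This function vanishes on the top and on the lateral boundary of $C$. On the bottom, it is at most $\Phi_0(2e_3)$. Since $\gamma<2$, we have $\Phi_0(2e_3)<\Phi_0(5e_3)$. We may thus choose $h$ so that $\Phi(5e_3)>\max_{\partial C}\Phi$. Multiplying $h$ by a large constant, we arrange that $\frac\pi2F_0-\frac14\Phi$ is smaller at $5e_3$ than anywhere on $\partial C$. For all large $j$, the area of $\Sigma_{(\xi,\lambda_j)}$ then has a local minimum in the interior of $C$. The corresponding spheres have the asserted properties. \qed

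\end{document}
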